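# Universality of Delaunay subdivisions and triangulations in dimension three

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *primary basic* semialgebraic set is defined by polynomial equations and strict inequalities over $\mathbb Z$. We use three spaces of labelled realizations:

- $\mathcal R_{\rm ins}(P)$: inscribed realizations of a polytope $P$, modulo Möbius transformations;
- $\mathcal R_{\rm del}(T)$: point sets with Delaunay subdivision $T$, modulo similarities;
- $\mathcal R_{\rm pol}(P)$: realizations of the cone over $P$, modulo linear maps.

### Previous results

Mnëv [M] proved universality for polytopes, and Richter-Gebert [RG] proved it for non-simplicial 4-polytopes. Adiprasito and Padrol [AP] proved it for simplicial polytopes of unbounded dimension.

Adiprasito, Padrol and Theran [APT] showed that every primary basic set $S$ is homotopy equivalent to some $\mathcal R_{\rm ins}(P)$ and some $\mathcal R_{\rm del}(T)$. For open $S$ they obtained simplicial $P$ and $T$ whose realization spaces have $S$ as a homotopy retract, and deduced $\exists\mathbb R$-completeness. In all their results the dimension grows with $S$. They conjectured homotopy equivalence in $\mathbb R^3$, for subdivisions and for triangulations.

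The bounded-dimension problem is recorded as open in [PZ, §5] and [SCM, CG72], and I know of no later progress. Even NP-hardness of recognizing simplicial polytopes of fixed dimension is listed as open in [KP].

### New results

**Theorem 1.** For every nonempty primary basic set $S$ there are an inscribable 4-polytope $P$, a Delaunay subdivision $T$ in $\mathbb R^3$, an integer $k$, and homeomorphisms
$$\mathcal R_{\rm ins}(P)\cong\mathcal R_{\rm del}(T)\cong S\times\mathbb R^k .$$

**Theorem 2.** Let $S$ be defined by strict inequalities. There is a simplicial 3-sphere $\Sigma$ with a vertex $o$ of degree four such that the following hold, where $T$ consists of the faces not containing $o$.

1. These are equivalent: $S\ne\emptyset$; $\Sigma$ is polytopal; $\Sigma$ is inscribable; $T$ is a Delaunay triangulation in $\mathbb R^3$.
2. $S$ is a homotopy retract of each of $\mathcal R_{\rm pol}(\Sigma)$, $\mathcal R_{\rm ins}(\Sigma)$ and $\mathcal R_{\rm del}(T)$. That is, there are maps $S\to\mathcal R\to S$ whose composite is homotopic to the identity.

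For inequalities of bounded degree, $\Sigma$ is computable in polynomial time.

Feasibility of strict quadratic inequalities is $\exists\mathbb R$-complete [M, Sh], and the problems below lie in $\exists\mathbb R$ by guessing coordinates. Hence:

**Corollary.** It is $\exists\mathbb R$-complete to recognize Delaunay triangulations in $\mathbb R^3$, inscribable simplicial 4-polytopes, and boundary complexes of simplicial 4-polytopes.

**Theorem 3.** Every nonempty open primary basic set is homotopy equivalent to the realization space of a Delaunay triangulation, and of an inscribed simplicial polytope, in some dimension.

Theorem 1 proves the conjecture of [APT] for subdivisions, in a stronger form. Theorem 2 brings their triangulation theorem down to dimension three. This dimension is optimal, since the planar realization spaces are contractible by Rivin's work [R]. Theorem 3 answers the other question raised in [APT]. I do not prove homotopy *equivalence* for *triangulations* in fixed dimension; that part of the conjecture remains open.

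Call a vertex $o$ of a $d$-polytope $P$ *stacked* if it lies in exactly $d$ facets, all simplices. Let $T$ consist of the faces not containing $o$. Stereographic projection from a stacked vertex gives $\mathcal R_{\rm ins}(P)\cong\mathcal R_{\rm del}(T)$ [APT, §4.1]. So it suffices to construct polytopes with a stacked vertex.

## 2. Arithmetic on a line

Following an idea of Shor [Sh], we use totally ordered variables $v_0<\dots<v_N$. There are three kinds of relation.

- $(+)$: $v_i+v_l=v_j+v_k$, where $i<j<k<l$.
- $(\times)$: $(v_k-v_i)(v_k-v_j)=(v_l-v_k)(v_m-v_k)$, where $i<j<k<l<m$.
- $(Q)$: eight consecutive terms, forced by $(+)$ relations to have the form $t\pm r_1,\dots,t\pm r_4$ with $0<r_1<\dots<r_4$, satisfy $r_1^2+r_4^2=r_2^2+r_3^2$.

**Lemma 4.** For every primary basic set $S$ there is a system of $(+)$ and $(\times)$ relations whose solution space $V$, modulo increasing affine maps, is homeomorphic to some $S\times\mathbb R^k$. The same holds with $(Q)$ in place of $(\times)$.

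If $S$ is defined by strict inequalities, the first system has two further properties.

(a) Each term is the last term of at most one relation.

(b) For every compact $K\subset S$ and every $\rho_0$, the projection $V\to S$ has a continuous section over $K$ along which the terms of each relation form an increasing affine image of
$$(0,1,\rho,\rho+1)\quad\text{or}\quad(-\rho-1,-\rho,0,1,\rho^2+\rho),\qquad\rho>\rho_0.\tag{1}$$

For bounded degree the construction takes polynomial time.

*Proof.* Substitute $s_i=(x_i-x_i')/x_0$ with positive $x_0,x_i,x_i'$. This multiplies $S$ by a Euclidean factor. Each condition becomes $U=W$ or $U>W$, where $U,W$ are nonzero forms of equal positive degree with nonnegative integer coefficients.

We represent positive numbers by lengths of intervals, and build the sequence from left to right in blocks. The first point of each block is unconstrained. The first block is an interval that we take as the unit. Each variable also gets a two-point block.

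A relation $(+)$ copies an earlier length into the current block. Thus a three-point block produces $X+Y$, or produces $X-Y$ while enforcing $X>Y$. Squares can be produced in either of two ways.

- Take five points whose first three gaps are $1,1+X,1$, and impose $(\times)$. The third and fifth points are at distance $2+3X+X^2$.
- Take a $(Q)$ block with $r_1=1$, $r_2=3+X$, $r_4=r_3+1$. Then $2r_3=7+6X+X^2$.

Both blocks are correctly ordered for all $X>0$, and a subtraction gives $X^2$. From $2XY=(X+Y)^2-X^2-Y^2$ we obtain $U$ and $W$, multiplied by the same power of two. A difference block imposes $U>W$, and one extra relation $(+)$ imposes $U=W$.

A solution is determined by the variables and the arbitrary positive gaps between blocks. This proves the first claim and (a).

For (b), put $x_0=t$, $x_i'=tM$, $x_i=t(M+s_i)$, with $M$ and then $t$ large. Every number that gets squared is then large. Finally, space the blocks far apart. ∎

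## 3. Proof of Theorem 1

Take the system with $(+)$ and $(Q)$. Append two *calibration blocks*, each consisting of four points with unit gaps. Add two unconstrained terms $v_0,v_1$ at the beginning and one, $v_N$, at the end. Normalize $v_0=0$ and $v_N=1$. The solution space $V$ is still $S$ times a Euclidean space.

We place subsets of $\{v_i\}$ on vertical lines. As in [RG], information is passed along a tree.

### 3.1 A labelled polygon

We build a dissection $\Pi$ of a polygon. Its vertices $a$ receive labels $I_a$ with $\{0,1,N\}\subset I_a\subset\{0,\dots,N\}$.

Start with a quadrilateral $q_1q_2q_3q_4$. Its labels contain all indices, with these exceptions:

- In every $(Q)$ block, $q_2,q_3,q_4$ omit the innermost one, three and two pairs, respectively.
- In the first calibration block, $q_3,q_4$ omit the inner pair. In the second, $q_2,q_3$ do.

Suppose both ends of a boundary edge have label $I$. Gluing on a triangle labelled $(I,I,I)$ gives two such edges. Gluing on $(I,I,I')$ and then $(I,I',I')$ gives a boundary edge labelled $I'$; call this a *step*. Unless stated otherwise, a step deletes one index.

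On $q_1q_2$ glue a triangle whose new vertex has label $I_{q_1}$. From it grow:

- for each relation $(+)$, a branch reaching $\{0,1,i,j,k,l,N\}$, followed by a step deleting $j$ and $k$ together;
- a *plumb branch*, ending in two adjacent triangles with all labels $\{0,1,2,N\}$;
- a branch ending in a triangle $\tau$ with all labels $\{0,1,N\}$.

On $q_2q_3$ glue a triangle whose new vertex has label $I_{q_2}$, and grow a second plumb branch from it. Finally, on a free side $bc$ of $\tau$, glue a triangle with a new unlabelled vertex $e$.

A *wall* of $a$ is a pair of consecutive elements $i,j$ of $I_a$. Its position is $(v_i+v_j)/2$. Two facts follow directly from the construction.

**(W1)** In each cell of $\Pi$, the order of the walls of its vertices, including coincidences, is the same for all $v\in V$.

**(W2)** In a step, all walls of $I'$ but one are walls of $I$. In passing from $q_1$ to $q_2$ or $q_4$, or from $q_2$ to $q_3$, every new wall coincides with an old one, by the symmetry of the blocks.

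For $v\in V$ and $\zeta\in(0,1)$, put $Z_a=\{v_i:i\in I_a\}$ and $Z_e=\{\zeta\}$. Let $w_a(t)=\operatorname{dist}(t,Z_a)^2$, and let $M_a(t)$ be the set of points of $Z_a$ nearest to $t$. Consider
$$\varphi=w_{q_1}-w_{q_2}+w_{q_3}-w_{q_4}.$$

It vanishes except at distance $s<(r_3+r_4)/2$ from the centre of a $(Q)$ block. For $s\le(r_1+r_2)/2$ it equals $2s(r_2+r_3-r_1-r_4)$. The bracket is positive, because $(Q)$ implies $r_2-r_1>r_4-r_3$. For the remaining $s$ we have $w_{q_1}=w_{q_2}$ and $w_{q_3}>w_{q_4}$.

So $\varphi\ge0$, and $\varphi>0$ exactly when $0<s<(r_3+r_4)/2$. These intervals are bounded by prescribed walls.

### 3.2 The intended realizations

Let $p=(p_a)$ be planar points in strictly convex position, in the cyclic order of $\Pi$, with the $p_{q_i}$ forming a rectangle. Consider the configuration
$$\bigcup_a\{p_a\}\times Z_a\subset\mathbb R^3 .$$

Let $D_t$ be the regular subdivision of $p$ with heights $|p_a|^2+w_a(t)$. Minimizing the distance from a centre at height $t$ shows that the Delaunay faces are exactly the sets
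$$\bigcup_{a\in\sigma}\{p_a\}\times M_a(t),\qquad t\in\mathbb R,\ \sigma\in D_t.\tag{2}$$

Call $(v,\zeta,p)$ *admissible* if every $D_t$ refines $\Pi$. Then $D_t$ is $\Pi$, with the rectangle split along $q_2q_4$ when $\varphi(t)>0$. By (W1) and the sign pattern of $\varphi$, the list (2) is the same for all admissible triples. So is the face structure of the convex hull. Adding a vertex $\infty$ and applying inverse stereographic projection therefore gives an inscribed 4-polytope of one fixed type $P'$.

**Lemma 5.** The space of admissible triples, with $p$ taken modulo isometries, is homeomorphic over $V\times(0,1)$ to some $V\times(0,1)\times\mathbb R^k$.

*Proof.* Write $p=\lambda\hat p$, where $\hat p$ has diameter one. Triangulate the rectangle by $q_2q_4$. Admissibility means strict convexity of the lifting across each interior edge of $\Pi$, for all $t$. This condition has the form
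$$\lambda^2\kappa(\hat p)+\ell(t)>0 .$$
Here $\kappa>0$ is the planar Delaunay condition, and $\ell$ is a combination of four functions $w_a$ whose coefficients depend on $\hat p$ and sum to zero.

For edges other than $bc$, $\ell$ vanishes outside $[0,1]$. For $bc$, it is a positive multiple of $w_e-w_b$. In either case its minimum is nonpositive and is attained in $[0,1]$. Hence admissibility says that $\Pi$ is the Delaunay subdivision of $\hat p$ and that $\lambda>\lambda_0(v,\zeta,\hat p)$, where $\lambda_0\ge0$ is continuous.

The cells of $\Pi$ are glued along a tree. So, as in [R], $\hat p$ is parametrized by the angles of the triangles and the angle of the rectangle's diagonal. Convexity and the Delaunay conditions are strict linear inequalities in these angles.

This open convex set is nonempty. Put all points on the circumcircle of a rectangle, and move the added vertices outward by tiny amounts that increase rapidly in the order of gluing. ∎

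### 3.3 There are no other realizations

Take an inscribed realization of $P'$ and project it stereographically from the vertex $\infty$.

The points belonging to a labelled vertex $a$ form a 2-face together with $\infty$. They therefore lie on a line $L_a$, in the prescribed order. Likewise, the points of index $0$ lie in a *bottom plane* and those of index $N$ in a *top plane*. Coinciding walls of adjacent vertices give a quadrilateral 2-face, hence four concyclic points.

**The lines are parallel.** Adjacent lines share the wall $\{0,1\}$, so they are coplanar. The three lines of a triangle are not all in one plane, so they are concurrent or parallel. The same then holds for all lines in an edge-connected family of labelled triangles. There are two such families, and each contains a plumb branch.

Suppose the lines of a family meet at $O$. Consider the four lines at the end of its plumb branch. By the power of a point, consecutive levels on them are related by a map
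$$X\mapsto O+\mu\,\frac{X-O}{|X-O|^2}.$$
Here $\mu\neq0$, since different lines have no common vertex. The composite of the three maps has the same form.

The four bottom points are not concyclic, since they span two different 2-faces. Their plane misses $O$, since it does not contain the lines. Their images are therefore not coplanar. But these images lie in the top plane, a contradiction.

Both families contain $L_{q_2}$, so all lines except possibly $L_{q_4}$ have one direction, which we call vertical. The line $L_{q_4}$ lies in two distinct planes through $L_{q_1}$ and $L_{q_3}$, so it is vertical too.

**The top and bottom planes are horizontal.** Two vertical chords of a circle have midpoints at the same height. Thus over a plumb branch the top plane arises from the bottom plane by three reflections in horizontal planes. Over $\tau$ it arises by two. Hence both planes are horizontal. Normalize their heights to $0$ and $1$.

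**The heights solve the system.** Let $v_i$ be the heights on $L_{q_1}$. Each wall coincidence equates two sums of two heights. Suppose a line has heights $v_i$, and the sums for all walls but one of an adjacent line are known in this way. Working upward from $0$ and downward from $1$ determines all heights on that line.

By (W2), every line in a branch belonging to a relation $(+)$ has heights $v_i$. In its last step, the coincidence of $\{i,l\}$ with $\{j,k\}$ gives the relation. So all $(+)$ relations hold, and the blocks are symmetric. By (W2) again, every line has heights $v_i$.

Let $p_a$ be the horizontal positions, and let $(\alpha_i)$ be the affine dependence of the four points $p_{q_i}$. They are concyclic, so $\sum\alpha_i|p_{q_i}|^2=0$. At the centre $t$ of each calibration block or $(Q)$ block, (2) prescribes a cell with two points on each $L_{q_i}$. Its circumcentre has height $t$, so
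$$\sum\alpha_iw_{q_i}(t)=0 .$$

The calibration blocks give $\alpha_3+\alpha_4=\alpha_2+\alpha_3=0$. Thus $\alpha$ is proportional to $(1,-1,1,-1)$, and the cyclic quadrilateral is a rectangle. The other blocks now give $(Q)$. Hence $v\in V$.

The facets containing $\infty$ force $p$ to be in strictly convex position and $0<\zeta<1$. Every prescribed Delaunay face lies over a cell of $\Pi$, so (2) shows that each $D_t$ refines $\Pi$. Thus $\mathcal R_{\rm ins}(P')$ is the space in Lemma 5.

### 3.4 Adding a stacked vertex

Write $b_i=(p_b,v_i)$, $c_i=(p_c,v_i)$ and $\bar e=(p_e,\zeta)$. Obtain $P$ by stacking a vertex $o$ on the facet $\{\infty,\bar e,b_0,c_0\}$. A realization of $P$ is a realization of $P'$ together with a point beyond this facet and beneath its four neighbours.

In $\mathbb R^3$ this places $o$ in the open tetrahedron with base $\bar eb_0c_0$ and apex $(p_e,0)$, and outside the closed ball $B$ circumscribing $\bar e,b_0,b_1,c_0,c_1$.

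The ball contains the base, and its centre has height $v_1/2$. If $\zeta\ge v_1$, it also contains the apex, and there is no position for $o$. If $\zeta<v_1$, each segment from the apex to an interior point of the base lies outside $B$ on an initial interval, whose length varies continuously. The positions of $o$ then form a trivial $\mathbb R^3$-bundle.

Hence $\mathcal R_{\rm ins}(P)$ is homeomorphic to $V$ times a Euclidean space. ∎

## 4. Simplicial 4-polytopes from flip sequences

### 4.1 Sweeps

Consider a polygon with vertices $1,\dots,n,\infty$. A *flip sequence* $\mathcal F$ is a sequence of its triangulations, from $\Delta_0$ to $\Delta_1$, related by diagonal flips, in which no deleted diagonal returns. Viewing flips as tetrahedra, as in [STT], define $\Sigma(\mathcal F)$ to have two new vertices $u_0,u_1$ and these facets:

- the flipped quadrilaterals;
- $u_j\cup\tau$ for each triangle $\tau\in\Delta_j$, $j=0,1$;
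- $u_0u_1\cup s$ for each side $s$ of the polygon.

This is a simplicial 3-sphere. That is clear when there are no flips, and each flip is a bistellar move.

Let $(x_a,z_a)$, with $x_1<\dots<x_n$, lie on the graph of a strictly convex function. Heights $f\in\mathbb R^n$ define a regular subdivision $\Delta(f)$ of the polygon. Its faces are the zero sets of the nonnegative *test functions*
$$a\mapsto f(a)+\gamma z_a+\mu x_a+\nu,\qquad\gamma\ge0,$$
with $\infty$ included when $\gamma=0$.

A *sweep* is an affine path $f_\theta$, over a compact interval, such that both end subdivisions are triangulations and no cell ever has more than four vertices. It is *parabolic* if $z_a=x_a^2$.

By interpolating test functions, each face occurs during an interval of times. A quadrilateral occurs at only one time: otherwise its coplanarity condition would hold identically, and its set of times would be open and closed. So a sweep yields a flip sequence, with simultaneous flips ordered arbitrarily.

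Rescale time to $[0,1]$, and consider the cone in $\mathbb R^5$ generated by
$$(1,x_a,z_a,f_0(a),f_1(a)),\quad\infty=(0,0,1,0,0),\quad u_1=(0,0,0,1,0),\quad u_0=(0,0,0,0,1).\tag{3}$$
Up to scale, its supporting functionals are $(\nu,\mu,\gamma,1-\theta,\theta)$ and $(\nu,\mu,\gamma,0,0)$. Hence its facets are simplicial exactly when $f_\theta$ is a sweep, and it then realizes $\Sigma(\mathcal F)$.

**Lemma 6.** The cone of a parabolic sweep deforms, through realizations of $\Sigma(\mathcal F)$, to the cone over an inscribed polytope. This can be done continuously in compact families.

*Proof.* Use coordinates $X_0,\dots,X_4$. Increase $z_a$ by $\eta^2(f_0(a)^2+f_1(a)^2)$, and add $(\eta,0,\eta,0,0)$ to $u_0$ and $u_1$. For small $\eta$ the simplicial type is unchanged. For $\eta>0$, all generators lie on one nappe of the Lorentzian cone
$$X_0X_2=X_1^2+\eta^2(X_3^2+X_4^2).\qquad∎$$

Now take any realization of the cone over $\Sigma(\mathcal F)$. An *abscissa* is a ratio $x=X_1/X_0$ of independent linear forms vanishing on the face $\{u_0,u_1,\infty\}$, with $X_0>0$ on the other vertices and $x_1\le x_n$.

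For planar points $(x_a,y_a)$ with $x_a<x_b<x_c$, "$b$ above $ac$" means that $b$ lies strictly above the segment $ac$.

**Lemma 7.** For every realization of $\Sigma(\mathcal F)$ and every abscissa, we have $x_1<\dots<x_n$. Moreover, there are numbers $y_a$ with the following property. Whenever $a<b<c$ and both $ac$ and $b\infty$ occur in $\mathcal F$, the point $b$ is above $ac$ if $ac$ occurs first, and below $ac$ otherwise.

*Proof.* Extend $X_0,X_1$ to coordinates and rescale the generators so that they have the form (3). The link of $u_0u_1$ is the cycle $1,\dots,n,\infty$. So the $x_a$ increase and the $(x_a,z_a)$ form a strictly convex chain. We obtain a sweep whose flip sequence $\mathcal F'$ has the same initial triangulation and the same quadrilaterals as $\mathcal F$.

Put $y=f_0$. The height of $f_\theta(b)$ over the chord $ac$ is affine in $\theta$. By the definition of test functions, it is positive when $ac$ is an edge and negative when $b\infty$ is an edge. This proves the claim for $\mathcal F'$.

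It remains to show that crossing diagonals occur in the same order in $\mathcal F$ and $\mathcal F'$. Let $Q$ be the first quadrilateral of $\mathcal F'$. Its sides and one diagonal are present initially. Since nothing returns, they stay present in $\mathcal F$ until $Q$ is flipped. We can therefore move this flip to the front of $\mathcal F$, without changing the order of any crossing pair. Remove the common first flip and apply induction. ∎

### 4.2 Layers

A *layer* is a list of triples $(x_a,y_a,h_a)$ with increasing $x_a$. Form the vectors $(1,x_a,x_a^2,y_a,h_a)$ and $(0,0,1,0,0)$. The layer's *signature* records the signs of all their $5\times5$ minors, and of all $4\times4$ minors in the first four coordinates. The layer is *generic* if none vanishes.

A generic layer has a parabolic sweep $h-\theta y$, for $\theta\in[-L,L]$ with $L$ large. It runs from $\Delta(y)$ to $\Delta(-y)$. By Cramer's rule, the signature determines these triangulations and the set of quadrilaterals. The proof of Lemma 7 shows that, if $ac$ and $b\infty$ both occur, then $ac$ occurs first exactly when $b$ is above $ac$ in the $(x,y)$-plane.

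We can *pad* a generic layer with a point at any new abscissa, choosing $y$ large and then $h$ much larger. Each new minor gets the sign of the cofactor of the large entry. So the new signature is determined by the old one and the position of the point in the order. Every old diagonal still occurs.

The next lemma combines many layers that share only their abscissae.

**Lemma 8.** Suppose we are given the signatures of $m$ generic layers on $n\ge3$ points. Consider the polygon with vertices $o$, then the pairs $(i,g)\in[n]\times[m]$ in lexicographic order, then $\infty$. It has a flip sequence $\mathcal F$ with these properties.

(a) The diagonals of the sweep of layer $g$ occur in $\mathcal F$ on the vertices $R_g=\{(i,g):i\in[n]\}\cup\{\infty\}$, and crossing ones occur in the same order.

(b) The vertex $o$ has degree four in $\Sigma(\mathcal F)$, and $\Sigma(\mathcal F)$ is computable from the signatures in polynomial time.

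(c) Suppose the signatures are realized by layers $(\xi,y_g,h_g)$ with common abscissae $\xi_1<\dots<\xi_n$. Then $\Sigma(\mathcal F)$ is realized by a parabolic sweep with $x_{(i,g)}=\xi_i+\sigma g$, for a small $\sigma>0$. This can be done continuously in compact families.

*Proof.* Ignore $o$ for now.

**An auxiliary path.** For any increasing $\xi$ and small $\sigma$, put
$$f_\theta(i,g)=g^2-2\theta g+\sigma g\,x_{(i,g)} .$$
Apart from $\infty$, the faces of $\Delta(f_\theta)$ are the sets of minimizers, on the grid $\{\xi_i\}\times[m]$, of
$$G(\xi,g)=\gamma\xi^2+\beta\xi g+\kappa g^2+\mu\xi+(\mu\sigma-2\theta)g,$$
where $\beta=\sigma(2\gamma+1)$ and $\kappa=1+\sigma^2(\gamma+1)$.

Call the sets with fixed $g$ rows, and those with fixed $i$ columns. For small $\sigma$:

- A column contains at most two minimizers, and they are consecutive. The same holds for rows if $\gamma>0$.
- Since $\beta>0$, no two minimizers $(i,g),(j,k)$ have $i<j$ and $g<k$.
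- If $\gamma\le1$, the real minimizer of $G(\xi,\cdot)$ varies by less than $1$ over $[\xi_1,\xi_n]$. So all minimizers lie in two adjacent rows.
- If $\gamma\ge1$, the real minimizer of $G(\cdot,g)$ varies over $[1,m]$ by less than the smallest gap of $\xi$. So all minimizers lie in two adjacent columns.

Thus for $\gamma>0$ the only possible cells with more than three vertices are
$$\begin{aligned}&\{(i,g),(i+1,g),(j,g+1),(j+1,g+1)\},&&j<i,\\&\{(i,g),(i,g+1),(i+1,k),(i+1,k+1)\},&&k<g.\end{aligned}\tag{4}$$

Each occurs at exactly one time. For the first kind, put $\bar\xi_i=(\xi_i+\xi_{i+1})/2$. Equality of the four values requires $\beta/2\gamma=\bar\xi_i-\bar\xi_j$. This has a unique solution $\gamma\in(0,1)$, and then $\mu$ and $\theta$ are determined. The four points minimize $G$ on their two rows. The real column minimizer equals $g+\frac12$ somewhere in $[\xi_1,\xi_n]$, so the third estimate excludes the other rows.

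For the second kind, the equation is $\beta(\xi_{i+1}-\xi_i)/2\kappa=g-k$. It has a unique solution $\gamma>1$, and the fourth estimate applies in the same way.

For $\gamma=0$, the function $G$ is affine on each row, with distinct slopes. So a cell with more than three vertices contains some $R_g$. The test function vanishing on $R_g$ takes the value
$$(k-g)(k+g-2\theta+\sigma x_{(i,k)})$$
at $(i,k)$. Hence $R_g$ is a cell for $\theta_g^-<\theta<\theta_g^+$, where $\theta_g^\pm=g\pm\frac12+O(\sigma)$, except that $\theta_1^-=-\infty$ and $\theta_m^+=\infty$. At the finite endpoints the cell gains one vertex, $q_g^-=(n,g-1)$ or $q_g^+=(1,g+1)$.

For $\theta\le1$, each region outside $R_1$ consists of a column and one further vertex. By the first observation it is triangulated as a fan from that vertex. The same holds outside $R_m$ for $\theta\ge m$. We use the time interval $[0,m+1]$.

**The flip sequence.** Follow this path for $\xi_i=i$. While $R_g$ is a cell, perform the flips of layer $g$ inside it.

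At time $\theta_g^+$, the path replaces $R_g$ and its adjacent triangle by the fan from $q_g^+$. Carry this out by repeatedly flipping a diagonal opposite $q_g^+$. Do the reverse at $\theta_g^-$.

No diagonal returns. Indeed, the diagonals of $R_g$ are never edges along the auxiliary path, and each edge along that path occurs during one interval. So we obtain a flip sequence satisfying (a). Its quadrilaterals are:

- those in (4);
- those of the layers;
- $q_g^\pm\cup\tau$ for the triangles $\tau\in\Delta(\mp y_g)$.

Its end triangulations are the fans above together with $\Delta(y_1)$ and $\Delta(-y_m)$, respectively.

**Realization.** Under the hypothesis of (c), put
$$f^\varepsilon_\theta(i,g)=f_\theta(i,g)+\varepsilon^2h_g(i)-\varepsilon(\theta-g)y_g(i).$$
On row $g$ the function $f_\theta$ is affine in $x$. So $f^\varepsilon_\theta$ induces on $R_g$ the subdivision $\Delta(h_g-sy_g)$, where $s=(\theta-g)/\varepsilon$.

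By compactness, for small $\varepsilon$ each cell of $\Delta(f^\varepsilon_\theta)$ lies in a cell of the auxiliary path at a nearby time. Near $\theta_g^\pm$ the number $|s|$ is large, so the induced subdivision of $R_g$ is $\Delta(\mp y_g)$. Therefore every cell with more than three vertices is on our list, and the end triangulations are as stated.

Conversely, every listed quadrilateral occurs.

- Those in (4) are given by nonsingular linear systems and strict inequalities, so they persist.
- Those of layer $g$ occur near $\theta=g$, where their test functions are positive on all other rows.
- For $\tau\in\Delta(\mp y_g)$, the test function vanishing on $\tau$ changes sign at $q_g^\pm$ near $\theta_g^\pm$, while all its other inequalities remain strict.

Finally, put $o$ to the left of all points, with a large constant height. This adds one triangle that is never flipped, giving (b). All constants can be chosen uniformly on compact families. ∎

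## 5. A gate

We use a one-sided form of Menelaus' theorem. In formulas, a point's name stands for its abscissa. Consider nine planar points
$$A<D<E<p<F<r<s<B<C$$
and the conditions
$$\begin{array}{llll}D\text{ above }AB,&D\text{ below }AE,&E\text{ below }AC,&F\text{ below }EB,\\ p\text{ above }DF,&F\text{ above }ps,&r\text{ above }Fs,&s\text{ above }rC.\end{array}\tag{5}$$

A *gate* is a generic layer satisfying (5) such that, for each condition "$b$ above/below $ac$" in (5), both $ac$ and $b\infty$ occur in its sweep. Being a gate depends only on the signature.

**Lemma 9.** Conditions (5) imply
$$\frac{(F-D)(C-A)}{C-D}<\frac{(E-A)(B-F)}{B-E}.\tag{6}$$
Conversely, any abscissae $A<D<E<F<B<C$ satisfying (6) belong to a gate with $p,r,s$ arbitrarily close to $F$.

*Proof.* The second row of (5) says that the slopes of $DF,pF,Fs,rs,sC$ strictly decrease. Hence $F$ is above $DC$.

Subtract an affine function of $x$ so that $y_A=y_B=0$. The first row gives $y_D,y_E,y_C>0$. Scale so that $y_C=C-A$; then $y_E<E-A$. Since $F$ is above $DC$ and below $EB$, the number $y_F$ exceeds the left side of (6) and is less than the right side.

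Conversely, put $y_A=y_B=0$, $y_C=C-A$, $y_D=\eta$ and $y_E=E-A-\eta$, with $\eta>0$ small. Place $F$ on $EB$ for the moment. By (6), $F$ is above $DC$. So we can choose
$$\operatorname{slope}(DF)>n_1>n_2>n_3>\operatorname{slope}(FC)>\operatorname{slope}(EB),\qquad n_1-n_2<n_2-n_3 .$$
Put $p,r,s$ at abscissae $F-\ell,F+\ell,F+2\ell$, so that $pF,Fr,rs$ have slopes $n_1,n_2,n_3$.

For small $\ell$, the second row of (5) holds and $r$ lies inside the triangle $EBC$. The parabola through $p,F,s$ passes below $r$, because $n_1-n_2<n_2-n_3$. It passes below the other five points too, because its leading coefficient tends to $-\infty$ as $\ell\to0$. Thus $pFs\in\Delta(y)$, and the diagonals $ps$ and $Fs$ occur. Now lower $F$ slightly. This preserves all these facts and completes (5).

Triangulate $ABC$ by successive stellar subdivisions at $E,D,F,r,p,s$. The result is regular and contains the edges $AB,AC,AE,EB,DF,rC$. Let $h$ be heights inducing it.

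For each edge $ac$, some affine function of $(x,y)$ supports $h$ exactly at $a$ and $c$. So $\{a,c,\infty\}$ is a cell of some $\Delta(h-\theta y)$. This gives all remaining diagonals. Their occurrence is an open condition, so a small perturbation of $y$ and $h$ makes the layer a gate. ∎

Since $C-A>C-D$ and $B-F<B-E$, inequality (6) implies
$$F<D+E-A.\tag{7}$$
Since $C-A>E-A$, it also implies $(F-D)(B-E)<(B-F)(C-D)$, that is,
$$(F-D)(F-E)<(B-F)(C-F).\tag{8}$$
Conversely, (7) implies (6) when $B,C$ are far enough to the right, and (8) implies (6) when $A$ is far enough to the left.

## 6. Proof of Theorem 2

Take the system with $(+)$ and $(\times)$ from Lemma 4. Each relation defines its last term, the *output*, as a function of its *inputs*:
$$\Psi=t_2+t_3-t_1\qquad\text{or}\qquad\Psi=t_3+\frac{(t_3-t_1)(t_3-t_2)}{t_4-t_3}.$$
On the convex set of increasing tuples, each partial derivative of $\Psi$ has constant nonzero sign. Terms that are not outputs are called *free*.

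As in the general-position constructions of [M, Sh], we trap each output between two bounds.

### 6.1 Four fixed gates

An *upper* gate forces output $>\Psi(\text{inputs})$ on certain of its points, its *terminals*. A *lower* gate forces the opposite inequality.

By (7), a gate with terminals $A,D,E,F$ is a lower gate for $(+)$. By (8), a gate with terminals $D,E,F,B,C$ is an upper gate for $(\times)$. Their mirror images under $x\mapsto-x$ give the other two kinds.

Let $t$ be a tuple satisfying the relation. A gate *$\delta$-approximates* $t$ if:

- each terminal is within $\delta$ of its entry of $t$, and $p,r,s$ are within $\delta$ of the entry of $F$;
- the remaining points, called *far*, are more than $1/\delta$ from all entries;
- no point equals an entry;
- each input is displaced in the direction that increases $\Psi$ for an upper gate, and decreases $\Psi$ for a lower gate.

The output of an upper gate then lies to the right of its entry, and that of a lower gate to the left.

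Such gates exist for every $\delta>0$. Displace the inputs slightly, choose the output to satisfy the strict inequality, move the far points out until (6) holds, and apply Lemma 9.

For the tuples (1), these conditions are semialgebraic in $\rho$, $\delta$ and the gate. Apply semialgebraic choice and cell decomposition [D, Chs. 3, 6] in the $(\rho,\delta)$-plane. We get $\rho_0$, a positive continuous function $\delta_0$, and for each of the four kinds a continuous family of approximating gates over
$$\{\rho>\rho_0,\ 0<\delta<\delta_0(\rho)\}.$$
In each family the signature is constant, and each point stays on a fixed side of its entry.

These four signatures and side patterns are finite data independent of $S$. They are preserved by increasing affine changes of $x$.

### 6.2 The sphere

Take one upper and one lower gate for each relation, numbered in order of their outputs. Order the free terms and all gate points as follows.

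- First come the far-left points, then clusters $0,\dots,N$, then the far-right points.
- Cluster $j$ has a centre, occupied by $v_j$ if that term is free and empty otherwise.
- Gate points assigned to $v_j$ lie on their prescribed sides of this centre, with earlier gates nearer to it.
- Among far points, earlier gates lie farther out.
- Points of one gate keep their own order.

Let $n$ be the total number of points. Pad each gate signature to all $n$ positions. Apply Lemma 8 and put $\Sigma=\Sigma(\mathcal F)$. This construction is purely combinatorial and takes polynomial time.

### 6.3 From a realization to a point of $S$

Take any polytopal realization of $\Sigma$ and any abscissa. Read each gate point in the row of its gate, and each free term in row $1$. By Lemma 7, these numbers are in the prescribed order. By Lemmas 7 and 8(a), every gate satisfies (5) or its mirror image. By Lemma 9, its terminals satisfy its inequality.

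We define $v_j$ inductively, so that it lies in the span of cluster $j$ and every input terminal in that cluster lies on its prescribed side of $v_j$. For a free term, use the number just read.

For an output, let $v_j$ be $\Psi$ of the previously defined inputs. These inputs are increasing, because the clusters are ordered. Let $v_j^-$ and $v_j^+$ be the output terminals of the two gates. Monotonicity gives
$$v_j^-<\Psi(\text{lower gate's inputs})<v_j<\Psi(\text{upper gate's inputs})<v_j^+ .$$
Every gate using $v_j$ as an input comes later. Its terminal therefore lies outside $[v_j^-,v_j^+]$, on the prescribed side. This completes the induction.

The $v_j$ are increasing and satisfy all relations, so they determine a point of $S$.

For each $\lambda\in(0,1)$ there is a unique abscissa taking the values $0,\lambda,1$ at the first, second and last finite vertices of the polygon. We have thus constructed a continuous map
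$$\Phi:\mathcal R_{\rm pol}(\Sigma)\times(0,1)\to S .$$
It is invariant under positive rescaling of the generators. Möbius transformations act by linear maps and such rescalings, so $\Phi$ is also defined on $\mathcal R_{\rm ins}(\Sigma)\times(0,1)$.

### 6.4 From $S$ to inscribed realizations

By semialgebraic triangulation [D, Ch. 8], $S$ deformation retracts onto a compact subset $K$. Take the section $K\to V$ from Lemma 4(b).

Realize the gates from the four families, beginning with the last gate. Choose each $\delta$ so small that the new points are nearer to their entries, and the new far points farther out, than all points placed before. By compactness these constants can be chosen uniformly on $K$. The resulting abscissae have exactly the order of §6.2.

Pad the layers, again with uniform constants. Lemma 8(c) gives a continuous map $\iota_0:K\to\mathcal R_{\rm pol}(\Sigma)$ through parabolic sweeps. In the abscissa of these sweeps, the free terms are recovered up to translation. Hence
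$$\Phi(\iota_0(s),\lambda(s))=s$$
for a continuous function $\lambda:K\to(0,1)$.

Lemma 6 deforms $\iota_0$ to a family $\iota$ of inscribed realizations. Deforming $\lambda$ to $\frac12$ shows that $\Phi(\iota(\cdot),\frac12)$ is homotopic to the inclusion $K\subset S$. Composing with the retraction $S\to K$ proves part 2.

In particular, if $S\neq\emptyset$ then $\Sigma$ is inscribable, and if $\Sigma$ is polytopal then $S\ne\emptyset$. Since $o$ is stacked, part 1 follows. ∎

## 7. Proof of Theorem 3

By [AP, Theorem 2], $S$ is homotopy equivalent to $\mathcal R_{\rm pol}(P)$ for a neighborly simplicial $d$-polytope $P$ with $d+4$ vertices. We may take $d\ge8$, since the oriented matroid that their construction starts from can be enlarged by lexicographic extensions. Then any four vertices span a face.

Stack a vertex on one facet to get $P'$. Let $T$ be the boundary of $P$ with that facet removed. Let $X$ be the space of realizations $p$ of $T$ as a regular triangulation of a fixed simplex in $\mathbb R^{d-1}$.

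A coordinate projection of an open set with convex fibres is a homotopy equivalence onto its image: a partition of unity gives a section. This applies to the following maps.

- $\mathcal R_{\rm pol}(P')\to\mathcal R_{\rm pol}(P)$ forgets the stacked vertex. It is onto.
- $\mathcal R_{\rm pol}(P')\to X$ projects from that vertex and forgets heights and scalings. It is onto.
- $\mathcal R_{\rm del}(T)\to X$ forgets the metric. Its fibre consists of the positive definite forms $Q$ of trace one for which the heights $Q(p_i)$ induce $T$.

It remains to show that the last map is onto. We use the duality familiar from ellipsoid fitting [SCPW].

Fix $p\in X$, and let $C\subset\mathbb R^{d+4}$ be the open convex cone of heights inducing $T$. If the fibre is empty, separation gives $\alpha\ne0$ such that $\alpha\cdot h\le0$ on $C$ and $\sum\alpha_iQ(p_i)\ge0$ for all positive semidefinite $Q$.

Since $C$ is invariant under adding affine functions, $\alpha$ annihilates them. Hence $\sum\alpha_i\ell(p_i)^2\ge0$ for every affine function $\ell$. Affine functions have codimension four in $\mathbb R^{d+4}$, so $\alpha$ has at most four negative entries.

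The corresponding vertices span a face of $T$. Some $h\in C$ vanishes on this face and is positive elsewhere. Since $\sum\alpha_i=0$, the vector $\alpha$ has a positive entry, so $\alpha\cdot h>0$. This is a contradiction.

Thus $\mathcal R_{\rm ins}(P')\cong\mathcal R_{\rm del}(T)\simeq X\simeq S$. ∎
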